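\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}[proposition]{Fact}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Pl}{Pl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\Aff}{Aff}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\km}{\operatorname{k}^{\rm M}}
\newcommand{\UIsom}{\underline{\Isom}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Pbb}{\mathbb P}
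\newcommand{\Gc}{\mathcal G}
\newcommand{\Oc}{\mathcal O}
\newcommand{\gf}{\mathfrak g}
\newcommand{\mf}{\mathfrak m}

\begin{document}
\title{Recognizing function fields among all fields from mod-$\ell$ Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a function field of transcendence degree $\geq 4$ over an uncountable field of characteristic zero, and let $L$ be an \emph{arbitrary} field.
We prove that every isomorphism between the mod-$\ell$ Milnor K-rings of $L$ and $K$ is induced, up to a scalar, by a unique place from $L$ to $K$.
The same holds for mod-$\ell$ abelian-by-central Galois groups.
If $L$ is also a function field of transcendence degree $\geq 4$, over any ground field, then this place is an isomorphism of fields.
In general it need not be surjective.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

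The program of {\sc Bogomolov} \cite{Bog} asks whether a function field of transcendence degree $\geq 2$ over an algebraically closed field is determined by its pro-$\ell$ abelian-by-central Galois group.
Over the algebraic closure of a finite field, this was proved by {\sc Bogomolov--Tschinkel} \cite{BT} and by {\sc Pop} \cite{Pop}.
{\sc Topaz} \cite{Top16} formulated the mod-$\ell$ version of the problem, and he solved it in transcendence degree $\geq 5$ when the rational quotients are given as extra data.
Both versions were recently settled over all algebraically closed fields in preprints of {\sc OpenAI} \cite{OAI1}, \cite{OAI2}.

These theorems compare two fields which are \emph{already known} to be function fields.
They do not say what the Galois group of $\C(X)$, for instance, implies about an unknown field having the same group.
The model for a statement of that kind is the theorem of {\sc Efrat} \cite{Efr} and {\sc Koenigsmann} \cite{Koe}: a field with the absolute Galois group of $\Q_p$ is $p$-adically closed.

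In this paper we prove such a statement for higher-dimensional function fields, using only the mod-$\ell$ abelian-by-central Galois group.
The ground field can be any uncountable field of characteristic zero, for example $\C$, $\mathbb R$, $\Q_p$, $\Q((t))$ or $\C(t_1,t_2,\dots)$.
Nothing is assumed about the geometry of the second field, and no constants, inertia groups or rational quotients are given.

\subsection{Places}

We fix a prime $\ell$ and write $\km_*(F)$ for the Milnor K-ring of a field $F$ modulo $\ell$.
The group $\km_1(F)=F^\times/\ell$ is written multiplicatively.

Let $w$ be a valuation of a field $L$ whose value group $wL$ is $\ell$-divisible, and let $\iota:Lw\hookrightarrow K$ be an embedding of its residue field.
Every element of $\km_1(L)$ is represented by a $w$-unit.
Taking residues and applying $\iota$ therefore defines a ring homomorphism
\[ (w,\iota)_*:\km_*(L)\rightarrow\km_*(K). \]
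We denote by $\Pl^\ell(L,K)$ the set of places $(w,\iota)$ for which this map is an \emph{isomorphism}.
Such a $w$ satisfies $1+\mf_w\subset L^{\times\ell}$.
The generalized power series field $L=K((t^\Q))$ shows that $w$ can be non-trivial.

\subsection{The Strategy}

Let $\psi:\km_*(L)\to\km_*(K)$ be an isomorphism and let $y\in L$.
The main difficulty is to show that the classes $\psi(y-a)$, for $a$ in a suitable subfield of $L$, lie in a single pencil.
In \cite{OAI2} this is deduced from a bound on their degrees, obtained by applying the Riemann--Hurwitz formula to residue fields of $L$.
When $L$ is arbitrary, its residue fields need not be finitely generated, and that bound is unavailable.

We use algebraic cycles instead.
The blow-up of a generic linear section of codimension three in a model of $K$ gives a projective plane.
Given suitable elements $y,y'\in L$ attached to two such planes, the Steinberg relation turns the class $\psi(y-y')$ into a divisorial correspondence between cyclic covers of the planes.
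These covers are therefore irregular, and a classical argument of {\sc de Franchis} produces a pencil.
For this to work, the two configurations must be defined over independent fields, and this is what uncountability provides.
Three pencils then give an action of an affine group on $\Pbb^1$, from which we read off a field embedding.

\subsection{Main Theorem (Galois variant)}

Let $\Gc_F$ denote the maximal pro-$\ell$ Galois group of $F$.
Following \cite{Top16}, put $\Gc^{(2)}=[\Gc,\Gc]\Gc^\ell$, and put $\Gc^{(3)}=[\Gc,\Gc^{(2)}]\Gc^\ell$ if $\ell\neq2$, resp. $\Gc^{(3)}=[\Gc,\Gc^{(2)}](\Gc^{(2)})^2$ if $\ell=2$.
Set $\Gc^a=\Gc/\Gc^{(2)}$ and $\Gc^c=\Gc/\Gc^{(3)}$.
We write $\UIsom^c(\Gc_K^a,\Gc_L^a)$ for the set of isomorphisms $\Gc_K^a\to\Gc_L^a$ which lift to isomorphisms $\Gc_K^c\to\Gc_L^c$, taken modulo $(\Z/\ell)^\times$.

\begin{maintheorem}[Galois variant]\label{thm:A}
Let $K$ be a function field of transcendence degree $\geq4$ over an uncountable field of characteristic zero, and let $L$ be any field.
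Assume that $K$ and $L$ contain primitive $\ell$-th roots of unity.
\begin{enumerate}
\item Kummer duality defines a bijection $\Pl^\ell(L,K)\to\UIsom^c(\Gc_K^a,\Gc_L^a)$.
\item If $L$ is a function field of transcendence degree $\geq4$ over some field, then it defines a bijection $\Isom(L,K)\to\UIsom^c(\Gc_K^a,\Gc_L^a)$.
\end{enumerate}
\end{maintheorem}

\subsection{Main Theorem (Milnor variant)}

We write $\UIsom^{\rm M}(\km_1(L),\km_1(K))$ for the set of isomorphisms $\km_1(L)\to\km_1(K)$ which extend to the Milnor K-rings, again modulo $(\Z/\ell)^\times$.
This is a condition on $\km_1$ and $\km_2$ only.
No roots of unity are needed in this variant.

\begin{maintheorem}[Milnor variant]\label{thm:B}
Let $K$ be a function field of transcendence degree $\geq4$ over an uncountable field $k$ of characteristic zero, and let $L$ be any field.
\begin{enumerate}
\item The canonical map $\Pl^\ell(L,K)\to\UIsom^{\rm M}(\km_1(L),\km_1(K))$ is a bijection.
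\item If $L$ is a function field of transcendence degree $\geq4$ over some field, then $\Pl^\ell(L,K)=\Isom(L,K)$.
\item If $\mu_\ell\subset K$, then $K$ has a subfield $L$, not isomorphic to $K$, for which $\km_*(L)\to\km_*(K)$ is an isomorphism.
\end{enumerate}
\end{maintheorem}

By (3), the embedding $\iota$ in (1) cannot be required to be surjective.
Taking $\ell=2$, we obtain a statement about quadratic forms.

\begin{maincorollary}\label{cor:C}
Let $K$ be as in Theorem \ref{thm:B}, and let $L$ be a field of characteristic $\neq2$ whose Witt ring is isomorphic to that of $K$.
Then $L$ has a valuation with $2$-divisible value group, whose principal units are squares and whose residue field embeds in $K$.
If $L$ is a function field of transcendence degree $\geq 4$, then $L\cong K$.
\end{maincorollary}

To our knowledge, part (1) of each theorem is new even for $k=\C$.
When both ground fields are algebraically closed, the bijection in part (2) is contained in \cite{OAI2}.
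Related results with \emph{integral} coefficients are due to {\sc Cadoret--Pirutka} \cite{CP}, who allow perfect ground fields, and to {\sc Bogomolov--Rovinsky--Tschinkel} \cite{BRT}, who obtain valuations from homomorphisms of multiplicative groups.
Both works start from the relation of algebraic dependence, which is the main thing that we have to recover.
For earlier work on Witt equivalence of function fields, see {\sc G\l adki--Marshall} \cite{GM}.

Our proof does not cover countable ground fields, positive characteristic, or transcendence degrees $2$ and $3$.
The essential uses of these three hypotheses are in Proposition \ref{prop:generic}, Proposition \ref{prop:hodge} and Lemma \ref{lem:collision}, respectively.

\subsection{A guide through the paper}
\begin{enumerate}[leftmargin=*]
\item In \S\ref{sec:local} we recall the local theory and construct the valuation $w$.
\item In \S\ref{sec:covers} we show that two relations in $\km_2$ force a cyclic cover of the plane to be fibred over a curve.
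\item In \S\ref{sec:pencils} we construct a field embedding from three pencils.
\item In \S\ref{sec:lines} we blow up generic linear sections and verify the hypotheses of \S\ref{sec:covers} and \S\ref{sec:pencils}.
\item Theorem \ref{thm:B} and Corollary \ref{cor:C} are proved in \S\ref{sec:B}, and Theorem \ref{thm:A} is proved in \S\ref{sec:A}.
\end{enumerate}

\section{Milnor K-theory and Valuations}\label{sec:local}

\subsection{Function fields}

A {\bf function field} $N|F$ is a finitely generated extension of positive transcendence degree.
A {\bf prime divisor} of $N|F$ is the valuation attached to a prime divisor on some normal model.
A class $h\in\km_1(N)$ is {\bf ramified} at a prime divisor $P$ if $\ord_P(h)\neq0$ in $\Z/\ell$.
Otherwise $h$ has a residue, which we call its restriction to $P$.
The tame symbol shows that if $\{h,h'\}=0$, with $h'$ ramified and $h$ unramified at $P$, then $h$ restricts trivially to $P$.
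The phrase ``almost all'' means ``all but finitely many.''

If $N$ contains an algebraically closed field, a {\bf Steinberg map} from a field $M$ is a homomorphism $\phi:M^\times/\pm1\to\km_1(N)$ with $\{\phi(x),\phi(1-x)\}=0$ for $x\neq 0,1$.
For distinct $x,x'\in M^\times$ and $\delta=\phi(x-x')$, it satisfies the two equivalent identities
\begin{equation}\label{eq:st}
\{\phi(x)/\delta,\phi(x')/\delta\}=0,\qquad \{\phi(x),\phi(x')\}=\{\phi(x)/\phi(x'),\delta\}.
\end{equation}

We use the following standard consequences of Kummer theory in characteristic zero.

\begin{fact}\label{fact:finite}
If $N'|N$ is finitely generated, then $\km_1(N)\to\km_1(N')$ has finite kernel.
If $N'|N$ is any extension in which $N$ is algebraically closed, then this map is injective.
If $Z$ is a normal variety over an algebraically closed field, then the classes which are unramified at all prime divisors on $Z$ form a finite group.
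\end{fact}

\begin{lemma}\label{lem:hilbert}
Let $K|k$ be a function field of characteristic zero and transcendence degree $\geq2$, with a normal model $X$.
Let $a,b_1,\dots,b_r\in\km_1(K)$ with $b_j\notin\langle a\rangle$ for all $j$.
Then there are infinitely many prime divisors on $X$ to which $a$ restricts trivially and every $b_j$ restricts non-trivially.
\end{lemma}
\begin{proof}
Choose $E\subset K$ purely transcendental over $k$ with $\trdeg(K|E)=1$, and represent $a$ by an element which is transcendental over $E$.
Put $K'=K(y)$ with $y^\ell=a$, where $y\in K$ if $a$ is an $\ell$-th power.
No $b_j$ is an $\ell$-th power in $K'$.
Since $E$ is Hilbertian, for infinitely many $c\in E^\times$ the place $y=c$ of $E(y)$ is inert in each of the fields $K'(\sqrt[\ell]{b_j})$.
Restricting these places to $K$ gives infinitely many closed points of the curve $K|E$ with the required property, and almost all of them are prime divisors on $X$.
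\end{proof}

\begin{lemma}\label{lem:level}
Let $f,f'$ be rational functions on a normal variety $Z$ of characteristic zero, with $f$ non-constant, and let $\epsilon\in(\Z/\ell)^\times$.
Suppose that $(f-n)/(f'-n)^\epsilon$ is unramified outside a fixed finite set of prime divisors on $Z$, for all large integers $n$.
Then $f=f'$ and $\epsilon=1$.
\end{lemma}
\begin{proof}
For large $n$, the function $f-n$ has a simple zero $P_n$ which is outside the finite set and is not a pole of $f'$.
Then $f'-n$ vanishes on $P_n$ as well.
So $f-f'$ has infinitely many zeros.
\end{proof}

\subsection{Alternating pairs}

For any field $F$, put $V(F)=F^\times/\pm F^{\times\ell}$ and $\gf(F)=\Hom(V(F),\Z/\ell)$.
Two elements $\sigma,\tau\in\gf(F)$ {\bf alternate} if $\sigma(x)\tau(1-x)=\sigma(1-x)\tau(x)$ for all $x\neq0,1$.
The {\bf centralizer} of $\sigma$ is the set of elements which alternate with it.

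For a valuation $v$ with units $U_v$ and principal units $U_v^1$, let $I_v\subset D_v\subset\gf(F)$ be the annihilators of $U_v$ and $U^1_v$.
Then $D_v/I_v=\gf(Fv)$.
By the ultrametric inequality, two elements of $D_v$ alternate if and only if their images in $\gf(Fv)$ do.
If $v,v'$ are incomparable, with finest common coarsening $v_0$, then the approximation theorem gives $U_v^1U_{v'}^1=U_{v_0}$, so that
\begin{equation}\label{eq:approx}
D_v\cap D_{v'}=I_{v_0}.
\end{equation}
We call $\sigma$ {\bf valuative} if it lies in some $I_v$.
There is then a coarsest such valuation, denoted $v_\sigma$.
It is obtained by dividing $vF$ by the largest convex subgroup killed by $\sigma$.

The next fact is the mod-$\ell$ case of the main theorem on C-pairs in \cite{Top17}.
It holds in every characteristic, and it goes back to the theory of rigid elements \cite{AEJ}; see also \cite[\S2]{OAI2}.

\begin{fact}\label{fact:alt}
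If $\sigma,\tau\in\gf(F)$ alternate, then there is a valuation $v$ such that $\sigma,\tau\in D_v$ and the image of $\langle\sigma,\tau\rangle$ in $D_v/I_v$ is cyclic.
\end{fact}

We include proofs of the following known consequences.

\begin{lemma}\label{lem:alt}
Let $\sigma\in\gf(F)$.
\begin{enumerate}
\item If $\sigma$ is valuative and $\sigma\in D_v$, then $v_\sigma$ and $v$ are comparable.
\item If $\sigma$ is valuative, then its centralizer is $D_{v_\sigma}$.
\item If the centralizer of $\sigma$ contains a non-alternating pair, then $\sigma$ is valuative.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion (1) follows from (\ref{eq:approx}) and the minimality of $v_\sigma$.

For (2), the centralizer certainly contains $D_{v_\sigma}$.
Let $\tau$ alternate with $\sigma$, and take $v$ as in Fact \ref{fact:alt}.
If $v$ refines $v_\sigma$, then $\tau\in D_v\subset D_{v_\sigma}$.
Otherwise $v$ is strictly coarser than $v_\sigma$ by (1).
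Then $\sigma\notin I_v$, so $\tau\in\langle\sigma\rangle+I_v\subset I_{v_\sigma}$.

For (3), suppose that $\sigma$ is not valuative and alternates with $\tau_1,\tau_2$.
Fact \ref{fact:alt} gives $v_i$ with $\sigma\in D_{v_i}$ and $\tau_i\in\langle\sigma\rangle+I_{v_i}$.
By (\ref{eq:approx}), $v_1$ and $v_2$ are comparable.
Using the finer one, we see that $\tau_1$ and $\tau_2$ alternate.
\end{proof}

An {\bf equivalence} between two fields $M$ and $N$ is an isomorphism $V(M)\cong V(N)$ whose dual preserves alternating pairs in both directions.
We treat equivalences as identifications.

\begin{lemma}\label{lem:partner}
Let a field $M$ be equivalent to a function field $N$ of transcendence degree $\geq2$, and let $P$ be a prime divisor of $N$.
Then there is a coarsest valuation $w_P$ of $M$ with $I_P\subset I_{w_P}$.
It satisfies $I_{w_P}=I_P$ and $D_{w_P}=D_P$, so the residue fields of $w_P$ and $P$ are equivalent.
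Distinct prime divisors give incomparable valuations.
\end{lemma}
\begin{proof}
The residue field of $P$ is a function field, so it has two distinct prime divisors $Q,Q'$, and $D_Q\cap D_{Q'}=0$.
By Lemma \ref{lem:alt}(2), the characters $\ord_Q$ and $\ord_{Q'}$ do not alternate, and no non-zero character alternates with both.
Hence $D_P$ contains a non-alternating pair, and $I_P$ is the set of elements of $D_P$ which alternate with all of $D_P$.

Now $D_P$ is the centralizer of $\ord_P$.
By Lemma \ref{lem:alt}, $\ord_P$ is valuative on $M$ and $D_{w_P}=D_P$.
The description of $I_P$ gives $I_{w_P}=I_P$.
Comparable valuations have nested groups $I$, which proves the last assertion.
\end{proof}

We call $w_P$ the {\bf partner} of $P$.

\subsection{The valuation $w$}\label{sub:w}

Let $K|k$ and $L$ be as in Theorem \ref{thm:B}, and let $\psi:\km_*(L)\to\km_*(K)$ be an isomorphism.
We may assume that $k$ is algebraically closed in $K$, and we put $\bar K=K\bar k$.

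If $\ell=2$, the identity $\{x,x\}=\{x,-1\}$ shows that $\{h,-\psi(-1)\}=0$ for all $h\in\km_1(K)$.
Taking tame symbols and using Lemma \ref{lem:hilbert}, we get $\psi(-1)=-1$.
Moreover, two characters alternate if and only if $\sigma\otimes\tau-\tau\otimes\sigma$ factors through $\km_2$.
So for every $\ell$, the map $\psi$ induces an equivalence between $L$ and $K$.

\begin{proposition}\label{prop:w}
There is a finest valuation $w$ of $L$ with $U_w^1\subset\pm L^{\times\ell}$, and its value group is $\ell$-divisible.
Its residue field $M=Lw$ has the following properties.
\begin{enumerate}
\item The map $\psi$ induces an equivalence between $M$ and $K$, and a Steinberg map $\bar\psi:M^\times\to\km_1(\bar K)$.
\item Every countable subset of $M$ lies in a countable subfield $M_0$ such that $\bar\psi(M_0^\times)$ is infinite, and such that $\bar\psi(M_0\cap U^1_{w'})$ is infinite for each valuation $w'$ of $M$ which is non-trivial on $M_0$.
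\end{enumerate}
\end{proposition}
\begin{proof}
As in the proof of Lemma \ref{lem:partner}, no non-zero element of $\gf(L)=\gf(K)$ alternates with all elements.
So $I_w=0$ whenever $D_w=\gf(L)$.
By (\ref{eq:approx}), the valuations with $D_w=\gf(L)$ form a chain, and the intersection of their valuation rings gives the finest one.
For this $w$ we have $V(L)=V(Lw)$, and (1) follows.

We claim that $\bar\psi(U^1_{w'})$ is infinite for each non-trivial valuation $w'$ of $M$.
Otherwise $\ord_P\in D_{w'}$ for almost all prime divisors $P$ on a fixed model of $K$.
Their partners on $M$ are pairwise incomparable, and each is comparable with $w'$.
So almost all of them refine $w'$, which gives $D_P\subset D_{w'}$.
By Lemma \ref{lem:hilbert}, the group $U^1_{w'}$ is then trivial in $V(M)$.
This contradicts the choice of $w$.

Let $c\in M^\times$ and $n\geq1$.
The set of valuations with $w'(c)>0$ is compact in the patch topology.
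Hence there is a finite set $T(c,n)\subset M$ such that $\bar\psi(T(c,n)\cap U_{w'}^1)$ has at least $n$ elements for each such $w'$.
For (2), take a sufficiently large countable subfield which contains $T(c,n)$ whenever it contains $c$.
\end{proof}

We call a subfield $M_0$ as in (2) {\bf saturated}.

\section{Cyclic Covers of the Plane}\label{sec:covers}

In this section and the next, $F$ is an algebraically closed field of characteristic zero and $N=F(\Pbb^2)$.
A {\bf pencil} is a subfield $E$ of $N$, of transcendence degree one over $F$, which is algebraically closed in $N$.
It is rational by L\"uroth's theorem, and we regard $\km_1(E)$ as a subgroup of $\km_1(N)$.
By Kummer theory, this subgroup consists of the classes which become trivial in $N\bar E$.

Fix $m\geq2$.
For $1\leq i\leq m$ put $e_i=1$ and $e_{i+m}=-1$, and let $\tau$ be the involution exchanging $i$ and $i+m$.
Let $h_1,\dots,h_{2m}\in\km_1(N)$ be linearly independent, and put $h=\prod h_i^{e_i}$.
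We say that the tuple $(h_i)$ is {\bf fibred} if there is a pencil $E$ such that:
\begin{itemize}
\item all quotients $h_i/h_j$ lie in $\km_1(E)$;
\item the curve $E(\sqrt[\ell]h)$ has positive genus, and every holomorphic $1$-form of $N(\sqrt[\ell]h)$ comes from it.
\end{itemize}
Here holomorphic forms are taken on smooth projective models.
The pencil is determined by the Albanese map of $N(\sqrt[\ell]h)$.
So the condition is unaffected by a change of the algebraically closed field over which the $h_i$ are defined.

\begin{proposition}\label{prop:hodge}
Let $(h_i)$ and $(h_i')$ be linearly independent $2m$-tuples on the first and second factor of $\Pbb^2\times\Pbb^2$, with products $h$ and $h'$ as above.
Suppose that
\[ \sum_i e_i\{h_i,h_i'\}=\{h/h',\delta\},\qquad \sum_i e_i\{h_i,h'_{\tau i}\}=\{hh',\delta^-\} \]
in $\km_2(F(\Pbb^2\times\Pbb^2))$, for some classes $\delta,\delta^-$.
Then at least one of the two tuples is fibred.
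\end{proposition}
\begin{proof}
All of the data is defined over a countable algebraically closed field, so we may assume that $F=\C$.
Let $U\subset\Pbb^2$ be a dense open set on which representatives of the $h_i$ are units.
Let $S^\circ=U(\sqrt[\ell]h)$, and let $S$ be a smooth projective $\mu_\ell$-equivariant compactification of $S^\circ$.
Define $U'$, $S'^\circ$ and $S'$ similarly.
We identify $\mu_\ell$ with $\Z/\ell$ in cohomology.

\vskip5pt\noindent\emph{Step 1: Two Hodge classes.}
The quotient of $S^\circ\times S'^\circ$ by the diagonal action of $\mu_\ell$ is the smooth variety $T=(U\times U')(\sqrt[\ell]{h/h'})$.
By the first relation, $\sum e_i\,h_i\cup h_i'\in\HH^2(T,\Z/\ell)$ vanishes at the generic point.
Since the Brauer group of $T$ embeds in that of its function field, this class is the Chern class of a line bundle.
Pull the line bundle back to $S^\circ\times S'^\circ$, extend it to $S\times S'$, and let
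\[ \xi\in\HH^1(S,\Z)\otimes\HH^1(S',\Z) \]
be the middle K\"unneth component of its Chern class.
It has Hodge type $(1,1)$.
Every boundary divisor is pulled back from one factor, so $\xi$ does not depend on the extension.
In particular, $\xi$ is invariant under the diagonal action.

The image of $\xi$ in $\HH^1(S^\circ,\Z/\ell)\otimes\HH^1(S'^\circ,\Z/\ell)$ is $\sum e_i\,h_i\otimes h_i'$.
The only linear relation among the $h_i'$ on $S'^\circ$ is $h'=1$.
For $i\neq j$ we may therefore contract with a functional sending $h'_i$ to $e_i$, $h_j'$ to $-e_j$, and the other $h'_n$ to $0$.
This gives:
\begin{equation}\label{eq:lift}
\text{each $h_i/h_j$ lies in the image of $\HH^1(S,\Z)\to\km_1(\C(S))$.}
\end{equation}
These classes are non-trivial, so $\xi\neq0$.
By symmetry, (\ref{eq:lift}) also holds for $S'$.
In the same way, the second relation gives a non-zero Hodge class $\xi^-\in\HH^1(S,\Z)\otimes\HH^1(S',\Z)$ which is invariant under the anti-diagonal action.

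\vskip5pt\noindent\emph{Step 2: Hodge types.}
A $\mu_\ell$-invariant holomorphic form of positive degree on $S$ descends to a smooth projective rational surface, so it is zero.
Thus $\HH^1(S,\C)$ is the sum of the eigenspaces $\HH^1(S)_\chi$ for the non-trivial characters $\chi$ of $\mu_\ell$, and these eigenspaces are Galois conjugate.
The same holds for $S'$.
Fix $\chi\neq1$.
Since $\xi$ and $\xi^-$ are rational, they have non-zero components in
\[ \HH^1(S)_\chi\otimes\HH^1(S')_{\bar\chi}\quad\text{and}\quad\HH^1(S)_\chi\otimes\HH^1(S')_{\chi}, \]
respectively, and these components have type $(1,1)$.
Suppose that $\HH^1(S)_\chi$ has only one Hodge type.
Then the opposite type occurs in both $\HH^1(S')_\chi$ and $\HH^1(S')_{\bar\chi}$, so both types occur in $\HH^1(S')_\chi$.
After possibly exchanging $S$ and $S'$, we may therefore assume that $\HH^{1,0}(S)_\chi$ and $\HH^{1,0}(S)_{\bar\chi}$ are both non-zero.

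\vskip5pt\noindent\emph{Step 3: The pencil.}
This step is the argument used by {\sc de Franchis} \cite{dF} for double planes.
For $\omega\in\HH^{1,0}(S)_\chi$ and $\omega'\in\HH^{1,0}(S)_{\bar\chi}$, the form $\omega\wedge\omega'$ is invariant, hence zero.
So any two forms in $W=\HH^{1,0}(S)_\chi+\HH^{1,0}(S)_{\bar\chi}$ have zero wedge product.
It follows that $W$ is pulled back by a morphism $f:S\to C$ to a curve, with connected fibres.
If $\dim W\geq2$, this is the Castelnuovo--de Franchis theorem \cite[IV.5]{BHPV}.
If $\dim W=1$, then $\ell=2$ and $S$ has irregularity one, and we use the Albanese map.

The subspace $f^*\HH^1(C,\C)$ is defined over $\Q$ and contains $\HH^1(S)_\chi$, so it is all of $\HH^1(S,\C)$.
Hence $f$ is the Albanese fibration, and $\mu_\ell$ acts faithfully on $C$.
Since $f$ is surjective on fundamental groups, we also have $f^*\HH^1(C,\Z)=\HH^1(S,\Z)$.
The field $E=\C(C)\cap N$ is a pencil with $h\in\km_1(E)$ and $\C(C)=E(\sqrt[\ell]h)$.
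By (\ref{eq:lift}), each $h_i/h_j$ becomes trivial in $N\bar E$, so it lies in $\km_1(E)$.
\end{proof}

\section{Pencils and the Affine Group}\label{sec:pencils}

Let $M_0\subset M_1$ be fields with $M_0$ infinite.
Let $\phi:M_1^\times\to\km_1(N)$ be a Steinberg map which is trivial on $M_0^\times$.
Throughout this section we assume:
\begin{enumerate}[label=(V)]
\item For every prime divisor $P$ of $N|F$, the character $\ord_P\circ\,\phi$ factors through a valuation of $M_1$ which is trivial on $M_0$.
\end{enumerate}

\subsection{Active and fibred elements}

Let $y\in M_1\smallsetminus M_0$.
By (V) and the ultrametric inequality, for each $P$ the function $a\mapsto\ord_P\phi(y-a)$ on $M_0$ is either constant, or non-zero for exactly one $a$.
In the second case we say that $P$ is {\bf private} to $a$.
We call $y$ {\bf active} if every $a\in M_0$ has a private divisor.
The classes $\phi(y-a)$ are then linearly independent.
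We call an active $y$ {\bf fibred} if there is a pencil $E_y$ such that $\phi(y-a)\in\km_1(E_y)$ for all $a\in M_0$.

A tuple $(a_1,\dots,a_{2m})$ of distinct elements of $M_0$, with $m\geq2$, is {\bf symmetric} if $a_i+a_{\tau i}$ does not depend on $i$.
Since $M_0$ is infinite, each of its finite subsets is contained in a symmetric tuple.

\begin{lemma}\label{lem:fibred}
Let $y$ be active.
If $(\phi(y-a_i))_i$ is fibred for every symmetric tuple $(a_i)$, then $y$ is fibred.
\end{lemma}
\begin{proof}
Fix one symmetric tuple, with classes $h_i$, product $h$ and pencil $E$.
Let $E'$ be the pencil of a symmetric tuple containing all of its entries.
Choose $P_i$ private to $a_i$.
The characters $\ord_{P_i}$ are non-zero on $h$, and they are pairwise non-proportional on the group generated by the $h_i/h_j$.
So the $P_i$ restrict to distinct places of $E'$ at which $h$ is ramified.
There are at least four of these, so $E'(\sqrt[\ell]h)$ has a non-zero holomorphic $1$-form.
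This form also comes from $E(\sqrt[\ell]h)$, whence $E'=E$.
Therefore $\phi(y-a)/\phi(y-b)\in\km_1(E)$ for all $a,b\in M_0$.

Choose a smooth projective model of $N$ on which $E$ defines a morphism.
Almost all of its fibres are integral.
Private divisors of distinct elements $b$ lie over distinct places of $E$.
For almost all $b$, the fibre over this place is integral, and it is private to $b$ because $\phi(y-b)/\phi(y-a)$ is ramified along it.
Fix $a$.
By (\ref{eq:st}) we have $\{\phi(y-a),\phi(y-b)\}=0$, so $\phi(y-a)$ restricts trivially to infinitely many fibres.
If $\phi(y-a)$ were non-trivial in $N\bar E$, the associated cyclic cover would have geometrically integral generic fibre, and hence almost all of its fibres would be integral.
Thus $\phi(y-a)\in\km_1(E)$.
\end{proof}

Suppose that $y$ is fibred, and let $C_y$ be the smooth projective curve with function field $E_y$.
Almost every point of $C_y$ has an unramified prolongation to $N$.
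Hence, after deleting a fixed finite set of points, the mod-$\ell$ divisors of the classes $\phi(y-a)$ on $C_y$ have pairwise disjoint supports.
We denote the resulting divisors by $\Delta^y_a$.
Almost all of them are non-zero, because $y$ is active.

\subsection{Constructing an embedding}

The last step of the next proof recovers a field from an action of its affine group on a curve.
The same mechanism underlies the group-configuration arguments of {\sc Evans--Hrushovski} \cite{EH} which are used in \cite{Top16}.

\begin{proposition}\label{prop:affine}
Let $s,t\in M_1$ be active and fibred, with $\{\phi(s),\phi(t)\}\neq0$.
Then there is an active $r\in M_1$ with the following property.
If $r$ is fibred, then there exist a field embedding $\iota:M_0\to F$, a non-constant $z\in N$, an $\epsilon\in(\Z/\ell)^\times$ and a curve $J\subset\Pbb^2$ such that, for every $c\in M_0$ and all sufficiently large integers $n$,
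\begin{equation}\label{eq:affine}
\phi(s-c-n)\,/\,(z-\iota(c)-n)^\epsilon\quad\text{is unramified on }\Pbb^2\smallsetminus J.
\end{equation}
\end{proposition}
\begin{proof}
By Tsen's theorem $\km_2(E_s)=0$, so $E_s\neq E_t$.
Choose a smooth projective model $S$ of $N$ with a morphism $S\to C_s\times C_t$.
This morphism is finite and \'etale over the complement of a curve $B$.
Let $\Aff(M_0)$ be the group of maps $g(a)=ba+c$ with $b\in M_0^\times$ and $c\in M_0$.
We write $|\Delta|$ for the support of a divisor.

\vskip5pt\noindent\emph{Step 1: Correspondences.}
Call $g$ \emph{good} if $|\Delta^s_{g(a)}|\times|\Delta^t_a|\not\subset B$ for infinitely many $a$.
If $n$ distinct maps are not good, then infinitely many fibres of $B\to C_t$ have at least $n$ points.
So almost all $g$ are good.

Let $g(a)=ba+c$ be good, and let $x\in S$ lie over a point of $|\Delta^s_{g(a)}|\times|\Delta^t_a|$ outside $B$.
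Up to units, $\phi(s-g(a))$ and $\phi(t-a)$ are prime-to-$\ell$ powers of two local parameters at $x$.
So their symbol has a non-zero iterated tame symbol at $x$.
In particular $s-bt-c\neq0$.
Put $\delta=\phi(s-bt-c)$.
Since $(s-g(a))-b(t-a)=s-bt-c$, the second identity in (\ref{eq:st}) shows that $\delta$ is ramified along some curve through $x$.
Indeed, a symbol $\{\ast,\delta\}$ with $\delta$ a unit at $x$ has zero iterated tame symbol.

There are infinitely many such points $x$, with distinct images in $C_s$ and in $C_t$.
Hence $\delta$ is ramified along an irreducible curve $\Gamma_g\subset S$ which dominates both $C_s$ and $C_t$.
Taking the tame symbol of (\ref{eq:st}) along $\Gamma_g$ gives
\begin{equation}\label{eq:gamma}
\phi(s-g(a))=\phi(t-a)\quad\text{in }\km_1(F(\Gamma_g)),\quad\text{for all }a\in M_0.
\end{equation}

Choose $b\neq0$ such that $a\mapsto ba+c$ is good for all $c$, write $\Gamma_c$ for the corresponding curve, and put $r=s-bt$.
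If $\phi(r-c')$ were ramified along $\Gamma_c$ for some $c'\neq c$, then (\ref{eq:gamma}) would hold on $\Gamma_c$ for both $c$ and $c'$.
The infinitely many classes $\phi(s-a-c)/\phi(s-a-c')\in\km_1(E_s)$ would then die in $F(\Gamma_c)$, contrary to Fact \ref{fact:finite}.
So $\Gamma_c$ is private to $c$, and $r$ is active.
From now on, assume that $r$ is fibred.

\vskip5pt\noindent\emph{Step 2: A bound.}
Almost all $\Gamma_c$ are general fibres of the pencil $E_r$.
So the genera of their normalizations, and their degrees over $C_s$ and $C_t$, are bounded.
The number of branch points of $F(\Gamma_c)|E_s$ is therefore bounded too.
By (\ref{eq:gamma}) we have $\phi(s-c)=\phi(t)$ on $\Gamma_c$.
Hence the cardinalities of the sets $|\Delta_c^s|$ are bounded.
Applying (\ref{eq:gamma}) to one fixed $g$ gives the same conclusion for $t$.

\vskip5pt\noindent\emph{Step 3: A minimal curve.}
Consider a one-variable function field $E|F$ with infinitely many non-zero mod-$\ell$ divisors $\Delta_a$ having disjoint supports.
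Say that a subfield of finite index containing $F$ \emph{carries} the family if almost all $\Delta_a$ are pulled back from it.

If two rational subfields $E',E''$ carry the family, then so does $E'\cap E''$.
To see this, choose two supports $A_1,A_2$ which are unions of unramified fibres over both subfields.
The divisor $(\deg A_2)A_1-(\deg A_1)A_2$ is the divisor of a function in $E'$ and of a function in $E''$.
So $E'\cap E''$ has finite index in $E$.
In a Galois closure of $E|E'\cap E''$, the Galois groups over $E'$ and $E''$ generate the whole group.
Thus almost all $\Delta_a$ have invariant pull-back and avoid the ramification locus, and these descend.

By Step 2, the subfields of $E_s$ which carry $(\Delta^s_a)$ have bounded index.
So there is a smallest one, say $E_s^0$, with curve $C^0_s\cong\Pbb^1$.
We regard almost all $\Delta_a^s$ as divisors on $C_s^0$.
Define $E_t^0$ and $C_t^0$ similarly.
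For good $g$, the divisors $\Delta^s_{g(a)}$ and $\Delta_a^t$ have the same pull-back to $F(\Gamma_g)$ for almost all $a$.
By minimality, $E_s^0=E_t^0$ inside $F(\Gamma_g)$.
This gives an isomorphism $C_t^0\to C_s^0$ which sends $\Delta^t_a$ to $\Delta^s_{g(a)}$ for almost all $a$.

\vskip5pt\noindent\emph{Step 4: The affine group.}
Every $g\in\Aff(M_0)$ has the form $g_1g_2^{-1}$ with $g_1,g_2$ good.
So there is an automorphism $\gamma_g$ of $C_s^0$ which sends $\Delta_a^s$ to $\Delta^s_{g(a)}$ for almost all $a$.
An automorphism preserving almost all $\Delta^s_a$ has finite order, and its fixed field carries the family, so it is trivial.
Hence $\gamma_g$ is unique, and $g\mapsto\gamma_g$ is an injective homomorphism $\Aff(M_0)\to\operatorname{PGL}_2(F)$.

The translations form an infinite abelian subgroup, whose Zariski closure is either a torus or a unipotent group.
The infinite group $M_0^\times$ acts faithfully on it by conjugation, which excludes the torus.
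So there is a coordinate $z$ on $C_s^0$ in which translation by $c$ acts as $z\mapsto z+\iota(c)$, where $\iota$ is additive and $\iota(1)=1$.
The homotheties normalize the translations and commute with each other.
After translating $z$, multiplication by $b$ therefore acts as $z\mapsto\iota(b)z$, and $\iota$ is a field embedding.
In particular $M_0$ has characteristic zero.

Let $\Xi_a$ be the translate of $\Delta^s_a$ by $-\iota(a)$.
For each $c$ we have $\Xi_{a+c}=\Xi_a$ for almost all $a$.
So there is a non-zero divisor $\Xi$ such that, for each $c$, we have $\Xi_{c+n}=\Xi$ for all large $n$.
Using the homothety $2$, we see that $\Xi$ is invariant under $z\mapsto2z$.
It does not contain $\infty$, as the $\Delta^s_a$ are disjoint.
Hence $\Xi=\epsilon\cdot[0]$ for some $\epsilon\neq0$, and $\Delta^s_{c+n}=\epsilon\cdot[\iota(c)+n]$.
The class in (\ref{eq:affine}) is thus ramified only over a fixed finite subset of $C_s$, which defines $J$.
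\end{proof}

\section{Generic Linear Sections}\label{sec:lines}

We return to the situation of \S\ref{sub:w} and fix a saturated subfield $M_0\subset M$.
Choose a transcendence basis $x=(x_1,\dots,x_d)$ of $K|k$.
Choose also a countable algebraically closed field $k_0\subset\bar k$ and a finite extension $K_0\subset\bar K$ of $k_0(x)$ such that
\[ \bar K=K_0\otimes_{k_0(x)}\bar k(x),\qquad\bar\psi(M_0^\times)\subset\km_1(K_0). \]
Since $k$ is uncountable, there is an uncountable set $\Theta\subset k^6$ such that the coordinates of all of its members, taken together, are algebraically independent over $k_0$.

\subsection{Exceptional planes}

For $\theta\in\Theta$, put
\[ \lambda_j=x_j-\theta_jx_4-\theta_{j+3}\qquad(j=1,2,3). \]
Let $\Lambda_\theta\subset\A^d$ be the common zero locus of these forms.
It is the preimage of a generic line in $\A^4$, and $k_0(x)$ embeds in $\bar k(\Lambda_\theta)$.
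By Bertini's theorem \cite[I.6]{Jou}, the preimage of a generic line in any integral $k_0$-variety dominating $\A^4$ is geometrically integral.
Hence
\[ R_\theta=K_0\otimes_{k_0(x)}\bar k(\Lambda_\theta) \]
is a field, and \emph{$K_0$ is algebraically closed in $R_\theta$}.
The order of vanishing along $\Lambda_\theta$ thus has a unique prolongation $v_\theta$ to $\bar K$.
Its residue field is $R_\theta(\Pbb^2)$, where $\Pbb^2$ has homogeneous coordinates $\lambda_1,\lambda_2,\lambda_3$.
The same statements hold with $\bar k$ replaced by any algebraically closed subfield containing $k_0(\theta)$.

The restriction of $v_\theta$ to $K$ is a prime divisor.
Let $w_\theta$ be its partner on $M$, and put $M_\theta=Mw_\theta$.
The equivalence between $M_\theta$ and $Kv_\theta$ gives Steinberg maps
\[ \tilde\phi_\theta:M_\theta^\times\to\km_1(R_\theta(\Pbb^2)),\qquad\phi_\theta:M_\theta^\times\to\km_1(\overline{R_\theta}(\Pbb^2)). \]
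Both send the residue of a $w_\theta$-unit $y$ to the residue of $\bar\psi(y)$.

\begin{lemma}\label{lem:plane}
The valuation $w_\theta$ is trivial on $M_0$.
The map $\phi_\theta$ is trivial on $M_0^\times$ and satisfies {\rm(V)}.
There are active $s_\theta,t_\theta\in M_\theta$ with $\phi_\theta(s_\theta)=\lambda_1/\lambda_3$ and $\phi_\theta(t_\theta)=\lambda_2/\lambda_3$.
\end{lemma}
\begin{proof}
A prime divisor $P$ of $\overline{R_\theta}(\Pbb^2)$ restricts to a prime divisor of $Kv_\theta$.
Let $w_P$ be its partner on $M_\theta$, so that $\ord_P\circ\,\phi_\theta$ factors through $w_P$.
Let $w'$ be the composite of $w_\theta$ and $w_P$.
The classes in $\bar\psi(M_0\cap U^1_{w'})\subset\km_1(K_0)$ die in the residue field of $R_\theta(\Pbb^2)$ at $P$, which is finitely generated over $R_\theta$.
By Fact \ref{fact:finite} there are only finitely many of them.
As $M_0$ is saturated, $w'$ is trivial on $M_0$.
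This proves the first assertion and (V).
The map $\phi_\theta$ kills $M_0^\times$ because $K_0\subset R_\theta$.

Let $P_j$ be the line $\lambda_j=0$.
Choose $s\in M_\theta^\times$ whose class in $V(Kv_\theta)$ is $\lambda_1/\lambda_3$.
By (\ref{eq:approx}), the finest common coarsening of $w_{P_1}$ and $w_{P_3}$ has $\ell$-divisible value group.
By the approximation theorem, we can multiply $s$ by an $\ell$-th power so that $w_{P_1}(s)>0>w_{P_3}(s)$.

Let $a\in M_0$.
The class $\phi_\theta(s-a)$ has order $-1$ along $P_3$.
Its divisor has degree zero modulo $\ell$, so it is ramified along another curve $P\subset\Pbb^2$.
If $P$ were not private to $a$, then $\phi_\theta(s)$ and $\phi_\theta(s-1)$ would both be ramified along $P$.
The first condition forces $P=P_1$, and the second then contradicts $w_{P_1}(s)>0$.
So $s_\theta=s$ is active.
The construction of $t_\theta$ is the same.
\end{proof}

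\subsection{Colliding two sections}

The next lemma realizes the product of two exceptional planes as a residue field.
Geometrically, we let two skew lines in $\A^4$ approach each other and rescale by the distance between them.

\begin{lemma}\label{lem:collision}
Let $k_0\subset k_1\subset k',k''$ be algebraically closed subfields of $\bar k$, with $k'$ and $k''$ linearly disjoint over $k_1$.
Let $\theta',\theta''\in\Theta$ have coordinates in $k'$ and $k''$ respectively, and assume that each tuple is algebraically independent over $k_1$.
Then there is a valuation $v$ of $\bar K$ with divisible value group which agrees with $v_{\theta'}$ on $K_0k'$ and with $v_{\theta''}$ on $K_0k''$.

Moreover, write the residue fields of these two restrictions as $R'(\Pbb^2)$ and $R''(\Pbb^2)$.
Then $\bar Kv$ embeds in $F(\Pbb^2\times\Pbb^2)$, for some algebraically closed $F$, in such a way that $R',R''\subset F$ and the two planes become the two factors.
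\end{lemma}
\begin{proof}
The function fields over $k'$ and $k''$ of the lines $\lambda'=0$ and $\lambda''=0$ in $\A^4$ both contain $k_1(x_1,\dots,x_4)$.
The slopes $\theta'_1,\theta'_2,\theta'_3$ are algebraically independent over this subfield, and similarly for $\theta''$.
Form a free composite of the two function fields over $k_1(x_1,\dots,x_4)$.
It receives a homomorphism from the subring $k'\otimes_{k_1}k''$ of $\bar k$.
Let $u$ be a valuation of $\bar k$ centred at its kernel.
Then $u$ is trivial on $k'$ and on $k''$.
Write
\[ \lambda_j'-\lambda_j''=\delta_j(x_4-c_j),\qquad\delta_j=\theta_j''-\theta_j',\quad c_j\in\bar k. \]
By construction the $\delta_j$ are $u$-units.
The $c_j$ have a common residue, namely the image of $x_4$, which is transcendental over $k'$ and over $k''$.
The $c_j$ themselves are distinct.
Let $\pi$ be one of $c_1-c_2$ and $c_1-c_3$ having the smaller value, and put $\gamma_j=(c_1-c_j)/\pi$.
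Then $u(\pi)>0$, and the $\gamma_j$ are $u$-integral, with residues which are not all equal.

On $\bar k(x)$, take the Gauss extension of $u$ in the variables
\[ X_j=\lambda'_j/\pi\quad(j=1,2,3),\qquad X_4=(x_4-c_1)/\pi,\qquad x_5,\dots,x_d. \]
Let $v$ be a prolongation to $\bar K$.
Its value group is divisible.
Let $F$ be an algebraic closure of $(\bar ku)(x_5,\dots,x_d)$.
The valuation $v$ is trivial on $k'(x_4,\dots,x_d)$, and the residues of $X_1,X_2,X_3$ are algebraically independent over $F$.
So on $k'(x)$ it is the order of vanishing along $\Lambda_{\theta'}$.
By uniqueness of the prolongation, it agrees with $v_{\theta'}$ on $K_0k'$.
The same applies to $\theta''$, using
\[ Y_j=\lambda_j''/\pi=X_j-\delta_j(X_4+\gamma_j). \]

Since $v$ is trivial on $K_0$ and $K_0|k_0(x)$ is separable, $\bar Kv$ is generated over $\bar k(x)v$ by the residues of $K_0$.
These are algebraic over the residues of $k_0(x)$, which lie in $F$.
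Thus $\bar Kv\subset F(X_1,\dots,X_4)$ and $R',R''\subset F$.

It remains to check that $([X_1:X_2:X_3],[Y_1:Y_2:Y_3])$ is a birational map $\A^4_F\dashrightarrow\Pbb^2\times\Pbb^2$.
For general $p,q\in F^3$, the equations
\[ \alpha p_j-\beta q_j-\delta_jX_4=\delta_j\gamma_j\qquad(j=1,2,3) \]
have a unique solution $(\alpha,\beta,X_4)$ in $F^3$.
It has $\alpha\beta\neq0$, because the residue of $(\delta_j\gamma_j)_j$ is not proportional to that of $(\delta_j)_j$.
\end{proof}

\subsection{Generic elements are fibred}

\begin{proposition}\label{prop:generic}
Suppose that an active $y_\theta\in M_\theta$ is given for each $\theta$ in a subset of $\Theta$.
Then $y_\theta$ is fibred for all but countably many of these $\theta$.
\end{proposition}
\begin{proof}
There are only countably many symmetric tuples in $M_0$.
If the assertion fails, then by Lemma \ref{lem:fibred} there is one symmetric tuple $(a_i)$ such that $(\phi_\theta(y_\theta-a_i))_i$ is not fibred for uncountably many $\theta$.
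Call these $\theta$ \emph{bad}.
Lift each $y_\theta$ to $M$, keeping the same notation, and represent the classes $\bar\psi(y_\theta-a_i)$ by $v_\theta$-units.
These finitely many units lie in $K_0k_\theta$ for some finitely generated extension $k_\theta\subset\bar k$ of $k_0(\theta)$.

We argue as in the $\Delta$-system lemma.
Consider a countable algebraically closed field $k_1$ with $k_0\subset k_1\subset\bar k$, together with an uncountable set of bad $\theta$ on which $\trdeg(k_1k_\theta|k_1)$ has a constant value.
Choose these so that the value is minimal.
After discarding countably many members, each $\theta$ in the set is algebraically independent over $k_1$.
Fix one member $\theta'$.
By minimality, the transcendence degree of $k_\theta$ does not drop over $k_1k_{\theta'}$, except for countably many members $\theta$.
So there is a member $\theta''$ such that the algebraic closures $k'$ of $k_1k_{\theta'}$ and $k''$ of $k_1k_{\theta''}$ are linearly disjoint over $k_1$.

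Put $y'=y_{\theta'}$ and $y''=y_{\theta''}$.
Put $h_i=\bar\psi(y'-a_i)$ and $h_i'=\bar\psi(y''-a_i)$, with products $h$ and $h'$.
The difference of $y'-a_i$ and $y''-a_i$ does not depend on $i$.
So (\ref{eq:st}) gives
\[ \sum_ie_i\{h_i,h_i'\}=\{h/h',\bar\psi(y'-y'')\}, \]
where the right-hand side is read as zero if $y'=y''$.
Now let $c=a_i+a_{\tau i}$ and replace $y''$ by $c-y''$.
This replaces $h_i'$ by $h'_{\tau i}$ and $h'$ by $1/h'$.
With the same convention, we obtain
\[ \sum_ie_i\{h_i,h_{\tau i}'\}=\{hh',\bar\psi(y'+y''-c)\}. \]
The valuation of Lemma \ref{lem:collision} has divisible value group, so it gives a ring homomorphism $\km_*(\bar K)\to\km_*(F(\Pbb^2\times\Pbb^2))$.
It sends $(h_i)$ and $(h_i')$ to their residues on the two exceptional planes, after a change of algebraically closed ground field.
By Proposition \ref{prop:hodge}, one of these two tuples is fibred.
This is impossible, since $\theta'$ and $\theta''$ are both bad.
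\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

\noindent\emph{Proof of (1):}
Let $\psi$ be given, and let $w$ and $M$ be as in Proposition \ref{prop:w}.
In Steps 1--4 we construct $\iota:M\to K$ such that $\psi$ is a scalar multiple of $(w,\iota)_*$ in degree one.

Fix a saturated $M_0$ and keep the notation of \S\ref{sec:lines}.
By Lemma \ref{lem:plane} and Proposition \ref{prop:generic}, the elements $s_\theta,t_\theta$ are fibred for all but countably many $\theta$.
Since $\{\lambda_1/\lambda_3,\lambda_2/\lambda_3\}\neq0$, Proposition \ref{prop:affine} supplies active elements $r_\theta$.
By Proposition \ref{prop:generic} again, one of these is fibred.
We fix such a $\theta$ and drop it from the notation.
We obtain $\iota:M_0\to\bar R$, $z$, $\epsilon$ and $J$ satisfying (\ref{eq:affine}).

The classes $\phi(s-a)$ are defined over $R$.
Applying Lemma \ref{lem:level} to $z-\iota(c)$ and its conjugates under $\Gal(\bar R|R)$, we see that $z\in R(\Pbb^2)$ and $\iota(M_0)\subset R$.
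Enlarge $J$ so that it is defined over $R$ and contains the line at infinity.
Let $Z$ be a normal model of $R|\bar k$.
We regard $\bar\psi(M_0^\times)\subset\km_1(K_0)$ as a subgroup of $\km_1(R)$.

\vskip5pt\noindent\emph{Step 1: The classes $\bar\psi(c)/\iota(c)^\epsilon$, for $c\in M_0^\times$, lie in a finite subgroup of $\km_1(R)$.}

Let $f_1,\dots,f_e\in R[\A^2]$ be equations of the affine components of $J$.
Let $A$ be the set of $a\in M_0$ for which one can write
\[ \tilde\phi(s-a)=\mu_a\,(z-\iota(a))^\epsilon\prod_jf_j^{n_j}\qquad\text{with }\mu_a\in R^\times,\ n_j\in\Z. \]
For each $c\in M_0$, we have $c+n\in A$ for all large $n$.

For almost all prime divisors $Q$ on $Z$, the $f_j$ and a fixed numerator and denominator of $z$ lie in $\Oc_Q[\A^2]$ and have non-zero reductions, and the reduction $\bar z$ is non-constant.
Fix such a $Q$.
For almost all $\beta$ in its residue field, $\bar z-\beta$ has a simple zero along a curve in $\A^2$ on which neither the denominator nor any $f_j$ vanishes identically.
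Let $A_Q$ be the set of $b\in A$ such that $\iota(b)\in\Oc_Q$ reduces to such a $\beta$.

Let $a,b\in A_Q$ be distinct.
The local ring of $\A^2_{\Oc_Q}$ at the generic point of the curve attached to $b$ is regular of dimension two.
Its parameters are $z-\iota(b)$ and a uniformizer of $Q$, and the $f_j$ are units in it.
By the first identity in (\ref{eq:st}), the class $\tilde\phi(s-a)/\bar\psi(b-a)$ restricts trivially to the divisor $z=\iota(b)$ of this local ring.
Computing its order at the closed point gives
\[ \eta(b-a)=\ord_Q(\mu_a),\qquad\text{where }\ \eta(c)=\ord_Q\bar\psi(c)-\epsilon\cdot\ord_Q\iota(c)\in\Z/\ell. \]
Since $\eta(-1)=0$, exchanging $a$ and $b$ shows that $\ord_Q(\mu_a)$ is independent of $a\in A_Q$.
Every $c\neq0$ with $\iota(c)\in\Oc_Q$ is a difference $(c+n)-n$ of elements of $A_Q$.
So $\eta(c)=\eta(1)=0$ for all such $c$, and hence for their inverses too.
The claim now follows from Fact \ref{fact:finite}.

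\vskip5pt\noindent\emph{Step 2: One has $\iota(M_0)\subset K_0$.}

Since $\bar\psi(M_0^\times)$ is infinite, Step 1 shows that $\iota(M_0)\not\subset\bar k$.
The field $M_0$ is therefore generated by the elements $c$ with $\iota(c)\notin\bar k$.
Fix such a $c$.
For large $n$, the function $\iota(c)-n$ has a simple zero $Q_n$ on $Z$ at which $\bar\psi(c-n)$ is ramified.
As this class comes from $K_0$, the valuation $Q_n$ is non-trivial on $K_0$.

Suppose that $\iota(c)$ is transcendental over $K_0$, and let $X_0$ be a model of $K_0|k_0$.
Descend $Z$ and $\iota(c)$ to a finitely generated extension of $k_0(\theta)$ and spread out.
We obtain a $k_0$-variety $\mathcal Z$, on which the $Q_n$ define distinct prime divisors, and a dominant rational map $\mathcal Z\dashrightarrow X_0\times\A^1$ with second coordinate $\iota(c)$.
By generic flatness, almost every $Q_n$ maps to a point of codimension at most one, which must be the generic point of $X_0\times\{n\}$.
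Then $Q_n$ is trivial on $K_0$, a contradiction.
So $\iota(c)$ is algebraic over $K_0$, and hence lies in $K_0$.

\vskip5pt\noindent\emph{Step 3: Gluing.}

For each saturated $M_0$ we now have a non-constant embedding $\iota:M_0\to\bar K$ and an $\epsilon$ such that $\bar\psi/\iota^\epsilon$ has finite image in $\km_1(\bar K)$.
By Lemma \ref{lem:level}, this property determines $\iota$ and $\epsilon$.
The map $\bar\psi$ is invariant under $\Gal(\bar k|k)$, so $\iota(M_0)\subset K$.
The saturated subfields form a directed family with union $M$, and by uniqueness the embeddings glue to $\iota:M\to K$, with a single $\epsilon$.
The map $\bar\psi/\iota^\epsilon$ has finite image on every countable subset of $M^\times$, so it has finite image on $M^\times$.

\vskip5pt\noindent\emph{Step 4: Removing the error.}

Consider the endomorphism $\chi=\epsilon\cdot(w,\iota)_*\circ\psi^{-1}$ of $\km_1(K)$.
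It preserves the vanishing of symbols.
By Step 3, we have $\ord_P\circ\,\chi=\ord_P$ for almost all prime divisors $P$ on a fixed model of $K$.

Let $a\in K^\times$, and let $P$ be such a divisor at which $a$ is a unit whose residue is an $\ell$-th power.
There is a $y\in K^\times$ such that $1-ay^\ell$ is a uniformizer at $P$.
From $\{a,1-ay^\ell\}=0$ we get $\{\chi(a),\chi(1-ay^\ell)\}=0$.
Hence $\chi(a)$ restricts trivially to $P$.
By Lemma \ref{lem:hilbert}, it follows that $\chi(a)\in\langle a\rangle$ for every $a$.
So $\chi$ is a scalar, and this scalar is $1$ because $\chi$ preserves some $\ord_P$.
Thus $\psi=\epsilon\cdot(w,\iota)_*$ on $\km_1(L)$, and $(w,\iota)\in\Pl^\ell(L,K)$.

\vskip5pt\noindent\emph{Step 5: Uniqueness.}

Let $(w,\iota)\in\Pl^\ell(L,K)$ be arbitrary.
Then $\iota(Lw)\not\subset k$.
If $w'$ is a non-trivial valuation of $Lw$, there is a $y$ with $w'(y)>0$ and $\iota(y)\notin k$.
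For large $n$ the function $\iota(1+ny)$ has a simple zero, so $1+ny$ is non-trivial in $V(Lw)$.
Hence $w$ is the valuation of Proposition \ref{prop:w}, which depends only on $L$.
By Lemma \ref{lem:level}, the embedding $\iota$ is determined by $(w,\iota)_*$, even when the latter is known only up to a scalar.

\vskip10pt\noindent\emph{Proof of (2):}
Let $L$ be a function field of transcendence degree $\geq4$ over $l$, and let $(w,\iota)\in\Pl^\ell(L,K)$.
If $w$ were non-trivial, it would be incomparable with some prime divisor $P$ of $L|l$.
Then (\ref{eq:approx}) would give $D_P=D_P\cap D_w=0$, which is false.
So $w$ is trivial and $L$ embeds in $K$.
Thus $l$ has characteristic zero, and it is uncountable because $\km_1(L)\cong\km_1(K)$ is.

We may therefore apply (1) and the same argument to $\iota_*^{-1}$.
This gives an embedding $\iota':K\to L$ such that $\iota\circ\iota'$ acts by a scalar on $\km_1(K)$.
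By the uniqueness in (1), $\iota\circ\iota'$ is the identity, so $\iota$ is surjective.

\vskip10pt\noindent\emph{Proof of (3):}
Fix $x\in K$ transcendental over $\Q$, and let $\kappa$ be the cardinality of $K$.
Make a list of length $\kappa$ in which every element of $K^\times$, and every formal finite sum of symbols with entries in $K^\times$, occurs cofinally often.
We construct an increasing chain $(L_\alpha)_{\alpha<\kappa}$ of relatively algebraically closed subfields of $K$, of cardinality at most $|\alpha|+\aleph_0$, over which $x$ is transcendental.
We start with the algebraic closure of $\Q$ in $K$ and take unions at limit ordinals.
At stage $\alpha$ we do the following, and then take the relative algebraic closure.
\begin{itemize}[leftmargin=*]
\item If the entry is $f\in K^\times$, adjoin $fy^\ell$, where $y\in K$ is transcendental over $L_\alpha(x,f)$.
\item Suppose that the entry is a sum of symbols with entries in $L_\alpha$ which vanishes in $\km_2(K)$.
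Let $Y$ be a Severi--Brauer variety over $L_\alpha$ with this class.
Then $Y\cong\Pbb^n$ over a finitely generated extension $L'\subset K$ of $L_\alpha(x)$.
A point of $\Pbb^n(K)$ which is generic over $L'$ gives a copy of $L_\alpha(Y)$ in $K$ which is algebraically independent from $L'$ over $L_\alpha$.
Adjoin this copy.
\item In all other cases adjoin nothing.
\end{itemize}
Let $L$ be the union of the chain.
The map $\km_1(L)\to\km_1(K)$ is surjective by the first operation, and injective because $L$ is algebraically closed in $K$.
By the Merkurjev--Suslin theorem \cite{MS}, $\km_2(L)$ embeds in the Brauer group of $L$.
So $\km_2(L)\to\km_2(K)$ is injective by the second operation.
Milnor K-rings are quadratic, so $\km_*(L)\to\km_*(K)$ is an isomorphism.
Since $x\notin L$, assertion (2) shows that $L$ is not isomorphic to $K$.
\qed

\begin{proof}[Proof of Corollary \ref{cor:C}]
An isomorphism of Witt rings preserves the fundamental ideal $I$, which is the unique ideal of index two.
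For $\ell=2$ one has $I/I^2=\km_1$ and $I^2/I^3=\km_2$, compatibly with products \cite{Mil}.
Now apply Theorem \ref{thm:B}.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Let $F$ be a field with a chosen primitive $\ell$-th root of unity.
Kummer theory and the Merkurjev--Suslin theorem \cite{MS} identify $\km_i(F)$ with $\HH^i(\Gc_F,\Z/\ell)$ for $i=1,2$.
Furthermore, a sum of cup products of classes in $\HH^1(\Gc_F^a,\Z/\ell)$ vanishes on $\Gc_F$ if and only if it vanishes on $\Gc_F^c$; see \cite{EM} or \cite[\S8]{Top16}.
Kummer duality therefore gives an injection
\begin{equation}\label{eq:kummer}
\UIsom^c(\Gc_K^a,\Gc_L^a)\hookrightarrow\UIsom^{\rm M}(\km_1(L),\km_1(K)),
\end{equation}
which does not depend on the choice of roots of unity.

By Theorem \ref{thm:B}(1), each element of the right-hand side comes from a unique $(w,\iota)\in\Pl^\ell(L,K)$.
The valuation $w$ has residue characteristic zero and its principal units are $\ell$-th powers, so it is $\ell$-henselian \cite[\S4.2]{EP}.
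Its value group is $\ell$-divisible, so $\Gc_L=\Gc_{Lw}$.
The embedding $\iota$ gives a homomorphism $\Gc_K\to\Gc_{Lw}$ which is bijective on $\HH^1$ and on $\HH^2$.
A homomorphism of pro-$\ell$ groups which is bijective on $\HH^1$ and injective on $\HH^2$ is an isomorphism \cite[(1.6.15)]{NSW}.
We thus obtain an isomorphism $\Gc_K^c\to\Gc_L^c$ which lifts the dual of $(w,\iota)_*$.
So (\ref{eq:kummer}) is surjective, and Theorem \ref{thm:A} follows from Theorem \ref{thm:B}(1) and (2).
\qed

\end{document}
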